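# Scalar-flat Kähler surfaces, trees of curves, and K-stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a K-stable polarised surface $(X,L)$ with $K_X\cdot L=0$ carries a scalar-flat, and therefore anti-self-dual, Kähler metric in $c_1(L)$. This is the Yau–Tian–Donaldson conjecture for scalar-flat surfaces without symmetries, in its original form, where no uniformity is built into the stability condition. When the metric does not exist, the obstruction is a convex path of divisors supported on trees of curves. In the borderline case the corners of this path solve a chain of quadratic equations, and Galois conjugation shows that they can be taken rational.

## 1. Introduction

A Kähler metric on a complex surface is anti-self-dual exactly when its scalar curvature vanishes, and its twistor space then carries a half-anticanonical divisor [26]. Dunajski and Tod [15] observed that the familiar explicit metrics of this kind have continuous isometry groups, and developed a local construction from linear equations on the space of plane conics. The corresponding global problem is to decide which compact surfaces, and which Kähler classes $\Omega$, admit such a metric when there is no symmetry to reduce the equations.

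The class must satisfy $c_1\cdot\Omega=0$, so that either $c_1$ is torsion or the surface is birationally ruled [31]. For minimal ruled surfaces the answer is given by stability of vector bundles [8]. LeBrun and Singer [22] treated blown-up ruled surfaces with a circle action, and gluing gives examples of every genus [21, 28]. Rollin [27] related existence to K-stability for certain iterated blow-ups and classes near the boundary of the Kähler cone.

The general answer proposed by the Yau–Tian–Donaldson conjecture is K-stability: every non-trivial normal ample test configuration should have positive Donaldson–Futaki invariant [13]. This is known for Fano manifolds with the anticanonical polarisation [10], and for toric surfaces [14], none of which is scalar-flat. For general polarisations, existence has been deduced from stronger conditions, which either enlarge the class of degenerations or require a uniform lower bound [9, 23, 7, 11, 30]. The strengthening is designed to catch limits of test configurations which are not algebraic, such as those with an irrational parameter found in [1]. We shall show that scalar-flat surfaces need no such strengthening.

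Our main tool is a *path*: a convex family $D_\tau$, $\tau\le T$, of effective divisors on a blow-up $Y$ of $X$, with $L-D_\tau$ nef (Definition 2.1). Its *action* is
$$
\mathcal M(D)=\int_{-\infty}^T (K_Y+\operatorname{supp}D_\tau)\cdot(L-D_\tau)\,d\tau .
$$

**Theorem 1.** *Let $L$ be an ample line bundle on a smooth complex projective surface $X$, with $K_X\cdot L=0$. The following are equivalent.*

1. *The class $c_1(L)$ contains a scalar-flat Kähler metric, and no non-zero holomorphic vector field on $X$ has a zero.*
2. *$(X,L)$ is K-stable.*
3. *Every non-zero rational polygonal path supported on a forest of curves has positive action.*

There is no restriction on the genus, the singular fibres or the position of the blown-up points. We do not treat irrational Kähler classes, or the polystable case in which $\mathbb C^*$ acts.

In §2 we identify the action with the non-Archimedean Mabuchi functional. In §3 we show that, if (1) fails, a single non-zero path has $\mathcal M\le0$ (Proposition 3.3). This needs an argument because a rational surface can contain infinitely many negative curves. In §4 we make the path polygonal. In §5 we make it rational (Theorem 5.3), and in §6 we show that it then comes from a test configuration. The plan of perturbing a borderline degeneration until it is piecewise linear is due to Donaldson [13] in the toric case.

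## 2. Paths of divisors

### 2.1. The action

A *model* is a birational morphism $\rho:Y\to X$ from a smooth projective surface. We write $K=K_Y$, and $L$ for $\rho^*L$, so that $L$ is nef and big and $K\cdot L=0$. The log discrepancy of a curve $E\subset Y$ over $X$ is $A(E)$. Divisors have real coefficients, $d_E$ is the coefficient of $E$ in $D$, and supports are reduced. A *forest* is a simple normal crossing divisor whose dual graph has no cycle. For effective $D$ put
$$
\Delta=\operatorname{supp}D,\qquad P=L-D,\qquad h(D)=(K+\Delta)\cdot P .
$$
Pulling back to a higher model does not change $h$.

If $L-D$ is pseudoeffective, the *envelope* $\widehat D$ is $D$ plus the negative part of the Zariski decomposition of $L-D$. It is the least divisor $\ge D$ with $L-\widehat D$ nef, so it is monotone and convex in $D$. Moreover $(L-\widehat D)\cdot E=0$ for every curve whose coefficient has been raised. There are fewer than $b_2(Y)$ such curves. Hence the envelopes of an increasing family on finitely many curves again involve finitely many curves.

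Suppose that $L-b$ is nef and $0\le D\le b$. Then $\widehat D\le b$, and nefness of $L-D$ need only be tested on the components of $b$. So in this range $\widehat D$ is a rational piecewise affine function of $D$.

**Definition 2.1.** A *path* is a family $D_\tau$, $-\infty<\tau\le T$, of effective divisors supported on a fixed simple normal crossing divisor in a model, such that the coefficients are continuous, convex and integrable, and each $P_\tau=L-D_\tau$ is nef. Its action is $\mathcal M(D)=\int h(D_\tau)\,d\tau\in(-\infty,\infty]$. It is *polygonal* if the coefficients are piecewise affine with finitely many corners, and *rational* if these functions and $T$ are defined over $\mathbb Q$.

Each coefficient is strictly increasing where it is positive. Therefore $P_\tau$ is big for $\tau<T$.

**Lemma 2.2.**

(i) *If $D$ is effective and $P$ is nef and big, every connected component of $\Delta$ contains a curve with $P\cdot E>0$.*

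(ii) *Let $B$ be a reduced curve, and $Z$ an effective divisor with negative definite support and no component in $B$. If $Z\cdot G\ge0$ for each component $G$ of $Z$ disjoint from $B$, then $(K+B)\cdot Z\ge0$.*

(iii) *If $\Gamma$ has simple normal crossings and $H^0(K+\Gamma)=0$, then $\Gamma$ is a forest, and the genera of its components sum to at most $q(X)$.*

**Proof.** (i) Otherwise the corresponding part $D_0$ of $D$ is orthogonal to $P$, so $D_0^2<0$ by the Hodge index theorem. But $D_0^2=D\cdot D_0=L\cdot D_0\ge0$.

(ii) Contract $(-1)$-curves of $Z$ disjoint from $B$ for as long as possible. Then $K+B$ is the pull-back of $K'+B'$ plus an effective exceptional divisor $R$ disjoint from $B$, and $R\cdot Z\ge0$. A remaining component $G'$ has $K'\cdot G'\ge0$ unless it is a $(-1)$-curve, and then it meets $B'$.

(iii) By duality $H^1(\mathcal O_Y)\to H^1(\mathcal O_\Gamma)$ is onto. So $\operatorname{Pic}^0(\Gamma)$ is compact, of dimension at most $q(X)$. □

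By (iii), $h(D_\tau)\ge0$ once $\Delta_\tau$ contains a cycle. Thus *stopping a path when the first cycle appears does not increase its action.*

If $P$ is nef, a $\rho$-exceptional curve $E\not\subset\Delta$ has $0\le P\cdot E=-D\cdot E\le0$. It is therefore disjoint from $\Delta$ and orthogonal to $P$. Hence $\Delta=\rho^{-1}\rho(\Delta)$, and
$$
h(D)=\operatorname{Ent}(D)-K_X\cdot\rho_*D,\qquad \operatorname{Ent}(D)=\sum_{E\subset\Delta}A(E)\,P\cdot E. \tag{2.1}
$$

### 2.2. Filtrations

Let $v_i=c_i\operatorname{ord}_{E_i}$, $1\le i\le r$, where the $E_i$ are curves on a model and $c_i\in\mathbb Q_{>0}$. Let $v_0$ be the trivial valuation, and put $A(v_i)=c_iA(E_i)$, $A(v_0)=0$. Real numbers $t=(t_0,\dots,t_r)$ define the *divisorial filtration*
$$
\chi:\qquad F^\lambda H^0(mL)=\{s:\ v_i(s)+mt_i\ge\lambda\ \text{ for all }i\}.
$$
Let $G_\tau$ be the least effective divisor in which each $E_i$ has coefficient at least $(\tau-t_i)/c_i$. The volume of $\chi$ is
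$$
S_L(t)=\tau_0+\frac1{L^2}\int_{\tau_0}^{t_0}\operatorname{vol}(L-G_\tau)\,d\tau,\qquad \tau_0\ll0 .
$$
We need the following results of Boucksom and Jonsson [5, 6]. The filtration has a Monge–Ampère measure $\mu=\sum m_i\delta_{v_i}$. Its energy $\|\mu\|_{L'}$ is a differentiable function of the ample class $L'$, homogeneous of degree one, and
$$
\|\mu\|_{L'}\ge S_{L'}(t')-\sum m_it_i'\quad\text{for all }L',t',\ \text{with equality at }(L,t). \tag{2.2}
$$
The Mabuchi functional of $\chi$ is $M(\chi)=\sum m_iA(v_i)+\frac d{ds}\big|_{s=0}\|\mu\|_{L+sK_X}$. It has two properties.

* **(A)** If $M(\chi)\ge\delta\|\mu\|_L$ for some $\delta>0$ and all divisorial $\chi$, then the K-energy is coercive, and condition (1) of Theorem 1 holds [6, 23, 9].
* **(B)** If $t$ is rational and $\chi$ is finitely generated, a rescaling of $\chi$ defines a normal ample test configuration with reduced central fibre. Its Donaldson–Futaki invariant is a positive multiple of $M(\chi)$, and it is non-trivial if $\|\mu\|_L>0$ [4, 6].

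Associate to $\chi$ the path $D_\tau=\widehat{G_\tau}$, pulled back to a log resolution. It ends at $t_0$, or at the pseudoeffective threshold if that comes first. Closely related forms of the next formula appear in [12] for one valuation, and in [24] for several.

**Proposition 2.3.** $\displaystyle M(\chi)=\frac2{L^2}\,\mathcal M(D)$ *and* $\displaystyle\|\mu\|_L=\frac2{L^2}\int P_\tau\cdot D_\tau\,d\tau$.

**Proof.** By (2.2), $M(\chi)$ is the derivative at $s=0$ of $S_{L+sK_X}\big((t_i+sA(v_i))_i\big)$, if that derivative exists. The factor $1/L^2$ is stationary, since $K_X\cdot L=0$. The volume is locally Lipschitz, and its gradient at a big class is twice the positive part. So we may differentiate under the integral, and the integrand becomes
$$
2P_\tau\cdot\Big(K_X+\sum_{E\subset\operatorname{supp}G_\tau}A(E)E\Big)=2h(D_\tau),
$$
by (2.1). In the same way $\|\mu\|_L$ is the derivative of $S_{sL}(t)$ at $s=1$, which is $\frac2{L^2}\int(P_\tau\cdot L-P_\tau^2)\,d\tau$. □

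We shall also use Artin's theorem [2] in the following form. Call a curve *null* for a nef and big $\mathbb Q$-divisor $P$ if it is orthogonal to $P$. If the null curves contract to rational singularities, then $P$ is semiample.

**Proposition 2.4.** (i) *Let $D$ be a non-zero rational polygonal path with $P_\tau$ semiample at the corners and at $T$. Then there is a non-trivial normal ample test configuration whose Donaldson–Futaki invariant is a positive multiple of $\mathcal M(D)$.*

(ii) *Each of the conditions (2), (3) of Theorem 1 implies that*
$$
\mathcal M(D)\ge0\quad\text{for every path }D. \tag{2.3}
$$

**Proof.** (i) Write each $d_E$ as the maximum of $0$ and some functions $(\tau-t_i)/c_i$, and put $t_0=T$. This gives a filtration with $G_\tau=D_\tau$. Between consecutive corners, its Rees algebra has a Veronese subalgebra which is the multisection ring of two semiample divisors. So the filtration is finitely generated. Its energy is positive by Lemma 2.2(i), and (B) applies.

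(ii) First let $D$ be rational and polygonal. Under (3), stop $D$ when a cycle appears. Under (2), apply (i) to $(1-\varepsilon)D$ and let $\varepsilon\to0$. This is allowed because the null curves of $(1-\varepsilon)P_\tau+\varepsilon L$ are $\rho$-exceptional.

For a general path, translate time to make $T$ rational. Approximate the coefficients in $L^1$ from below by non-negative rational piecewise affine convex functions, and take envelopes. The resulting paths $D'\le D$ satisfy
$$
h(D'_\tau)\le(K+\Delta_\tau)\cdot P'_\tau=h(D_\tau)+(K+\Delta_\tau)\cdot(D_\tau-D'_\tau).
$$
Integrating and passing to the limit gives (2.3). □

## 3. A path of non-positive action

**Lemma 3.1.** *There are constants $c,C>0$, depending only on $(X,L)$, such that every effective $D$ with $P$ nef, on any model, satisfies*
$$
d_E\le CA(E),\qquad P\cdot D\le C\operatorname{Ent}(D),\qquad |K_X\cdot\rho_*D|\le C,
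$$
*and $h(D)\ge c$ if $0<L\cdot D\le c$. If $L\cdot D=0$ and $D\ne0$, then $h(D)>0$.*

**Proof.** The multiplicities of an effective divisor $H$ on $X$ are bounded by a multiple of $L\cdot H$. So there is $\alpha>0$ with $\alpha\operatorname{ord}_EH\le A(E)\,L\cdot H$ for all $E$ and $H$. Adding to $D$ an effective divisor in the class $P+L$ gives the pull-back of some $H\equiv2L$. This proves the first two bounds. The third holds because $L\cdot D\le L^2$, and effective classes on $X$ are bounded by their degrees.

If $L\cdot D>0$, let $H$ be the multiple of $\rho_*D$ with $L\cdot H=\alpha$. Then $\operatorname{Ent}(D)\ge P\cdot\rho^*H$, so
$$
h(D)\ge\alpha-(H+K_X)\cdot\rho_*D\ge\alpha-O(L\cdot D).
$$
If $L\cdot D=0$, then $D$ is exceptional, $h=\operatorname{Ent}$, and $P\cdot D=-D^2>0$. □

For a reduced curve $\Gamma=\sum E_i$ on a model define
$$
I(Y,\Gamma)=2K^2+K\cdot\Gamma+\sum_{i<j}E_i\cdot E_j .
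$$
Suppose that $\Gamma$ has simple normal crossings. To *adjoin* an irreducible curve $G$ is to add it to $\Gamma$, and then blow up points where the crossings are not simple and normal, adding the exceptional curves, until no such point remains.

**Lemma 3.2.** *Adjoining $G$ increases $I$ by at least $(K+\Gamma)\cdot G$. If $\Gamma$ has simple normal crossings and $Y\setminus\Gamma$ is dominated by images of $\mathbb A^1$, then $I(Y,\Gamma)$ is bounded above in terms of $X$.*

**Proof.** Adding $G$ increases $I$ by $(K+\Gamma)\cdot G$. Blowing up a point at which the components have multiplicities $m_i$ changes $I$ by $2\sum m_i-3-\sum_{i<j}m_im_j$. The multiplicities which occur are $(m)$ with $m\ge2$, $(m,1)$ and $(m,1,1)$. The changes are $2m-3$, $m-1$ and $0$.

For the second claim take a dominant map $\mathbb P^1\times S\to Y$, with $S$ a curve, such that the preimage of $\Gamma$ lies in $\infty\times S$. On a general $\mathbb P^1$, the pull-back of $\Omega^1(\log\Gamma)$ injects into $\mathcal O(-1)\oplus\mathcal O$, and that of $K$ into $\mathcal O(-2)$. So $K+\Gamma$ and $\Omega^1(\log\Gamma)\otimes K$ have no sections. By duality and Riemann–Roch,
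$$
h^0(T_X)\ge\chi(T_Y(-\log\Gamma))=2K^2-10\chi(\mathcal O_X)+K\cdot\Gamma+\sum_i(1-g(E_i)).
$$
By Lemma 2.2(iii), $\Gamma$ has no more nodes than components, and $\sum g(E_i)\le q(X)$. □

**Proposition 3.3.** *If condition (1) fails, there is a non-zero path, supported on a forest, with $\mathcal M\le0$.*

**Proof.** *A minimising sequence.* For the path of a filtration, let $\ell$ be the length of time during which $L\cdot D_\tau>0$. By (2.1) and Lemma 3.1, $\int P\cdot D\le C(\mathcal M+C\ell)$. So an inequality $\mathcal M\ge\delta\ell$ for all these paths would imply (1), by (A). After affine changes of time we therefore have paths $D^n$ with $T=1$, with $L\cdot D^n_\tau>0$ exactly for $\tau>0$, and with $\limsup\mathcal M(D^n)\le0$.

Convexity gives $L\cdot D^n_\tau\le\tau L^2$ for $\tau\ge0$. Hence, for a fixed $\varepsilon>0$,
$$
h(D^n_\tau)\ge0\ \ (\tau\le0),\qquad h(D^n_\tau)\ge c\ \ (0<\tau<\varepsilon),\qquad h(D^n_\tau)\ge-C. \tag{3.1}
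$$
Once $K+\Delta^n_\tau$ has non-negative Kodaira dimension, $h$ stays non-negative. For large $n$ this cannot happen before time $\varepsilon$. Stopping there and rescaling, we may assume that $\kappa(K+\Delta^n_1)=-\infty$. By the theorem of Keel and McKernan [20, Theorem 1.1], the complement of $\Delta^n_1$ is then dominated by images of $\mathbb A^1$.

*A bounded configuration.* We build pairs $(Y_n,\Gamma_n)$, starting from $(X,\emptyset)$. Consider the components of $\rho_*D^n_1$ whose strict transforms $G$ are not in $\Gamma_n$ and satisfy $(K+\Gamma_n)\cdot G>0$. Let $R_n\le\infty$ be their least degree $L\cdot G$. If $R_n$ is bounded, adjoin one of least degree and repeat. By Lemma 3.2 this process ends. Passing to a subsequence, we obtain pairs in a bounded family with $R_n\to\infty$. The same lemma gives a uniform upper bound for $(K+\Gamma_n)\cdot G$.

We may assume that the model of $D^n$ dominates $Y_n$. Write the push-forward of $D^n_\tau$ as $\bar D^n_\tau+G^n_\tau$, where $\bar D^n_\tau$ is the part on $\Gamma_n$ and has support $\bar\Delta^n_\tau$. The class $L-\bar D^n_\tau-G^n_\tau$ is nef. In $G^n_\tau$, the coefficients of the curves of degree at least $R_n$ sum to at most $L^2/R_n$. Since $(Y_n,\bar\Delta^n_\tau)$ is log canonical,
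$$
h(D^n_\tau)\ge(K+\bar\Delta^n_\tau)\cdot(L-\bar D^n_\tau-G^n_\tau)\ge h(\bar D^n_\tau)-O(1/R_n). \tag{3.2}
$$

*The limit.* We use a generic limit, in the manner of [16]. Pass to a subsequence lying in one irreducible family, with constant numerical data, such that each proper closed subset of the base contains only finitely many terms. Let $(Y,\Gamma)$ be a very general member. Any given ample class or irreducible curve on $Y$ persists on $Y_n$ for large $n$.

The coefficients of $\bar D^n$ are convex and uniformly bounded. We may assume that they converge for $\tau<1$, and they then define a convex family $D_\tau$ on $\Gamma$. We extend it continuously to $\tau=1$. Testing against ample classes shows that $L-D_\tau$ is pseudoeffective. Let $N_\tau$ be its negative part.

No component $E$ of $\Gamma$ occurs in $N_\tau$. Otherwise, let $\xi$ be the effective divisor on $\operatorname{supp}N_\tau$ with $\xi\cdot E=-1$ which is orthogonal to the other components. Then $(L-D_\tau)\cdot\xi<0$. But on $Y_n$ the divisor $\xi$ is non-negative on every curve except $E$, and so $(L-\bar D^n_\tau)\cdot\xi\ge0$.

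A component $G$ of $N_\tau$ disjoint from $\Delta_\tau$ has $N_\tau\cdot G=L\cdot G\ge0$. Lemma 2.2(ii) now gives
$$
h(\widehat{D_\tau})=h(D_\tau)-(K+\Delta_\tau)\cdot N_\tau\le h(D_\tau)\le\liminf h(D^n_\tau).
$$
The last inequality follows from (3.2), because $\bar\Delta^n_\tau\supset\Delta_\tau$ for large $n$, and $L-\bar D^n_\tau$ is non-negative on the components of $\Gamma_n$. By (3.1) and Fatou's lemma, $\int h(\widehat{D_\tau})\,d\tau\le0$.

The family is not zero, for then $\liminf h(D^n_\tau)$ would be non-negative, and at least $c$ on $(0,\varepsilon)$. For $\tau\le0$ the divisor $D_\tau$ is exceptional and $L-D_\tau$ is nef. There $h=-\sum A(E)\,D_\tau\cdot E$ bounds a positive multiple of each coefficient, so the coefficients are integrable. Thus $\widehat D$ is a path on a log resolution.

Stop this path when a cycle appears. What remains is non-zero, since otherwise $h\ge0$ throughout, while $h>0$ near the start by Lemma 3.1. □

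## 4. Divisors on a forest

In this section we fix an effective divisor $b$ such that $L-b$ is nef and $\Gamma=\operatorname{supp}b$ is a forest. All divisors lie between $0$ and $b$. We shall replace nefness by inequalities which involve only two coefficients at a time.

### 4.1. Pushing

For $0\le x\le b_E$ let $N_E(x)$ be the envelope of $xE$. Let $n_{EG}(x)$ be its coefficient at $G$, and put $p_E(x)=(L-N_E(x))\cdot E$. These functions are rational and piecewise affine. The $n_{EG}$ are convex and non-decreasing, and vanish at $0$. By Lemma 2.2(i), $p_E(x)>0$ for $0<x<b_E$, and hence $n_{EE}(x)=x$.

Let $G$ be a neighbour of $E$. On the branch of $\Gamma$ beginning at $G$, the divisor $N_E(x)$ is the least solution of the nefness inequalities of that branch. Beyond $G$ it therefore agrees with $N_G(n_{EG}(x))$, and
$$
n_{EG}(x)=\min\{t\ge0:\ p_G(t)+n_{GE}(t)\ge x\}.
$$
The function $p_G+n_{GE}$ is concave, and its value at $b_G$ is at least $b_E$.

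Call $D$ *saturated* if $d_G\ge n_{EG}(d_E)$ for all neighbours $E,G$, or equivalently if $D\ge N_E(d_E)$ for all $E$. This holds when $L-D$ is nef, and it is preserved by taking maxima. Say that $E$ *pushes* its neighbour $G$ if $d_G=n_{EG}(d_E)>0$. Put $e_{GE}=d_E-n_{GE}(d_G)$. For saturated $D$ the preceding remarks give
$$
(L-D)\cdot G=p_G(d_G)-\sum_{E\text{ next to }G}e_{GE},\qquad 0\le e_{GE}\le p_G(d_G), \tag{4.1}
$$
with $e_{GE}=p_G(d_G)$ if $E$ pushes $G$.

**Proposition 4.1.** *If $D$ is saturated and $\operatorname{supp}D\subset\Delta\subset\Gamma$, then $h(\widehat D)\le(K+\Delta)\cdot(L-D)$.*

**Proof.** Consider the saturated $D'$ between $D$ and $\widehat D$ for which $(K+\Delta\cup\operatorname{supp}D')\cdot(L-D')$ is at most the right-hand side. This set is closed under increasing limits, so it has a maximal element. We may assume that $D$ itself is maximal, and it suffices to show that $L-D$ is nef.

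Suppose that $(L-D)\cdot E<0$. By (4.1), at least two neighbours $G$ have $e_{EG}>0$. For small $\varepsilon>0$ write
$$
\max\big(D,N_E(d_E+\varepsilon)\big)=D+\varepsilon W .
$$
The support $S$ of $W$ is a subtree which contains $E$ but not those two neighbours. Put $\Delta'=\Delta\cup S$. If $G\subset S$ and $G\neq E$, then $(L-N_E(d_E))\cdot G=0$, and $D\ge N_E(d_E)$ with equality at $G$. So $(L-D)\cdot G\le0$ for all $G\subset S$. To contradict maximality it remains to prove that $(K+\Delta')\cdot W\ge0$.

Root the tree at $E$. For $G\subset S$ with predecessor $G^-$, let $W^G$ be the part of $W$ on the branch beginning at $G$, and put $\sigma_G=-(K+\Delta')\cdot W^G$. We claim that $\sigma_G\le w_{G^-}$, and that $\sigma_G\le0$ if $W^G$ meets a curve of $\Delta'$ outside $S$.

If it meets no such curve, then $W^G$ is the whole derivative of $N_E$ on this branch. Its components are null for a nef and big class, and orthogonal to $w_{G^-}G^-+W^G$. Hence, by Lemma 2.2(ii),
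$$
\sigma_G=w_{G^-}-(K+G^-)\cdot W^G\le w_{G^-}.
$$
Otherwise let $G$ have $k$ successors in $\Delta'$. Adjunction gives $\sigma_G\le(1-k)w_G+\sum\sigma_{G'}$, summed over the successors in $S$. By induction one of the $k$ successors contributes at most $0$, and the others at most $w_G$ each. This proves the claim.

Finally, if $E$ has $k$ neighbours in $\Delta'$, at most $k-2$ of them lie in $S$. So $-(K+\Delta')\cdot W\le(2-k)w_E+(k-2)w_E=0$. □

### 4.2. Polygonal paths

**Proposition 4.2.** *If there is a non-zero path on a forest with $\mathcal M\le0$, then there is a polygonal one.*

**Proof.** Take $b=D_T$. Divide time into finitely many intervals such that, in the interior of each, the support $\Delta$ is constant and every $n_{EG}$ is affine on the range of $d_E$. Include a division point before $T$ at which $D\ne0$. On each interval the action is a constant plus a weighted sum of the integrals $\int d_E$. Saturation consists of inequalities $d_G\ge c\,d_E+c'$ with $c>0$, at most one for each direction of each edge, together with conditions on the range of single coefficients.

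On a bounded interval, a *modification* of a convex function is a convex function which lies below its chord and above its two end tangents. A vertical tangent at $T$ is omitted. Modifications stay in the original range, and modifications on subintervals glue to a modification on their union. We claim that there are piecewise affine modifications which satisfy the inequalities and do not increase the weighted sum.

We argue by induction on the number of vertices. Let $u$ be the function at a leaf, and $u'$ that at its neighbour, if there is one.

* If the weight of $u$ is non-negative, lower $u$ to the maximum of its end tangents and its lower bound $cu'+c'$.
* If the weight is negative, raise $u$ to the largest convex function below its chord and its upper bound, which also has the form $cu'+c'$.

Each operation preserves the opposite inequality. Afterwards there are finitely many subintervals, on each of which either $u=cu'+c'$ or $u$ is affine.

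Where $u=cu'+c'$, keep this relation and absorb the weight of $u$ into that of $u'$. The opposite inequality then concerns only the range of $u'$. Where $u$ is affine, fix it. The inequalities are then affine bounds on $u'$. Every modification preserves the upper one. It preserves the lower one too, once we subdivide at a point where $u'$ is closest to it. In both cases the leaf has been removed, and the claim follows.

On the unbounded interval $L\cdot\Delta=0$, since the action is finite. So both inequalities are present on every edge of $\Delta$, with $c'=0$. The same operations, using only the right end point, make $u=cu'$ on a smaller half-line. They leave a bounded interval, to be treated as above. Eventually each component of $\Delta$ carries a single function. Its weight is non-negative by Proposition 4.1 and Lemma 3.1, and we replace it by the positive part of its end tangent.

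We have obtained a non-zero saturated polygonal family. By Proposition 4.1, its envelope is the required path. □

## 5. Quadratic equations and Galois conjugation

From now until §6.2 we assume (2.3).

### 5.1. Critical paths

Call a polygonal path *critical* if $\mathcal M=0$ and $h(D_\tau)<0$ immediately before $T$. By Lemma 2.2(iii) its support $\Gamma$ is a forest.

A non-zero polygonal path with $\mathcal M=0$ can be stopped so as to become critical. Indeed, $\int^\tau h$ is non-negative and piecewise quadratic, and it is positive just after the start. We stop at its next zero. This is a corner, a double root or $T$, so it is rational if the path is rational.

**Lemma 5.1.** *For a critical path, $P_T$ is big, or numerically trivial, or numerically a positive multiple of the fibre $F$ of a ruling. If $h(D_T)<0$, the last case holds, $\Gamma$ consists of a section $C$ and components of fibres, and $d_C(T)=L\cdot F$.*

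**Proof.** We have $h(D_T)\le0$. If $P_T^2=0$ and $P_T\not\equiv0$, then $P_T\cdot D_T=P_T\cdot L>0$. So $\Gamma\cdot P_T>0$ and $K\cdot P_T<0$. After contracting $(-1)$-curves orthogonal to $P_T$, the cone theorem shows that $P_T$ is a multiple of the fibre of a ruling.

Let $h(D_T)<0$. If $P_T$ were big, we could continue the path linearly past $T$, take envelopes, and make the action negative. So $P_T$ is a multiple of $F$, and $(K+\Gamma)\cdot F<0$ gives $\Gamma\cdot F=1$. □

Fix a critical path. If $h(D_T)=0$, put $b=D_T$. Otherwise let $b$ be $D_T$ plus a small multiple of each fibre which contains a component of $\Gamma$. In both cases §4 applies. The support and the pushing relations change only at finitely many times.

Suppose that $E$ pushes $G$ at a time $\tau<T$. Since $P_\tau$ is nef and $p_G(d_G)>0$, (4.1) shows that $G$ is pushed by no other curve and does not push $E$. It also shows that $G$ pushes all its other neighbours in $\Delta_\tau$. So $\Delta_\tau$ splits into *clusters*, each consisting of one unpushed curve, its *source*, and the curves reached from it by pushing.

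At time $T$ the same holds for curves with irrational coefficient, because $p_G$ cannot vanish at an irrational point of $(0,b_G]$. In a cluster, either all coefficients are rational or none is.

We need three more notions.

* A *period* is a curve together with a maximal open interval of time during which it is a source.
* A *piece* is a maximal part of a period on which the coefficient of that curve is affine.
* A *bond* is an edge together with a maximal open interval during which both its curves are in the support and neither pushes the other. Both curves are then sources, so a bond joins two periods.

A period which ends before $T$ does so because its curve is pushed by a unique neighbour. A bond with that neighbour ends at the same time, and we call it the *parent bond* of the period. Every bond which ends before $T$ arises exactly once in this way. The periods and bonds which last until $T$ form a subforest of $\Gamma$. We root each of its trees, at $C$ if $h(D_T)<0$ and the tree contains $C$, and this defines their parent bonds.

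Passing to a parent either increases the end time, or keeps it and moves towards a source or a root. Hence **the periods form a rooted forest whose edges are the bonds, and each period other than a root ends when its parent bond ends.**

### 5.2. Moment equations

Let $k$ be a piece on a curve $E=E_k$, and use $x=d_E$ as a coordinate on it. Let $W$ be the $x$-derivative of the part of $D$ on the cluster of $E$. Define a signed measure $\nu_k$ on the range of $x$ to have density $-(K+\Delta_\tau)\cdot W$. This is a step function with rational values. If the piece begins at the time $s$ at which $E$ enters the support, add an atom at $x=0$ of mass
$$
P_s\cdot E=L\cdot E-\sum_{G\text{ next to }E}d_G(s).
$$
Transported to the time axis, these measures add up to $dh$. Let $\ell_k(x)$ be the affine function equal to $T-\tau$ on the piece. Then
$$
h(D_T)=\sum_k\int d\nu_k,\qquad \mathcal M(D)=\sum_k\int\ell_k\,d\nu_k. \tag{5.1}
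$$

Let $x_k(\tau)$ be the affine function which agrees with $d_E$ on the piece. Then
$$
D_\tau=\max_k N_{E_k}\big(x_k(\tau)_+\big). \tag{5.2}
$$
The function $d_E$ has a corner at each end of a piece other than $T$. Indeed, if it were affine near a time at which $G$ pushes $E$, the convex minorant $n_{GE}(d_G)$ would equal it on both sides of that time. It follows that, except at finitely many times, each positive coefficient in (5.2) is attained by exactly one piece.

If $h(D_T)<0$, call the last piece on $C$ *exceptional*. All other pieces are *ordinary*.

**Lemma 5.2.** *For an ordinary piece, $\int d\nu_k=\int x\,d\nu_k=0$, and the density is non-negative near the right end. For the exceptional piece, $\int(b_C-x)\,d\nu_k=0$. For any piece which begins at $x>0$, the density is non-negative near the left end.*

**Proof.** Let $\phi$ be convex and piecewise affine. If $x_k(T)=b_{E_k}$, assume that $\phi(b_{E_k})\le0$. In (5.2) replace $x_k$ by $x_k+\varepsilon\dot x_k\phi(x_k)$, with $\varepsilon>0$ small. The new family is convex, saturated and bounded by $b$. By Proposition 4.1 and (2.3) its action is non-negative.

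The times at which the combinatorics changes move by $O(\varepsilon)$. Away from them, the first variation is the integral of $\phi$ against the density. Moving the entry time $s$ of a curve $G$ contributes to first order only if $P_s\cdot G>0$. In that case $G$ enters through its own first piece, and the contribution is the atom. Hence $\int\phi\,d\nu_k\ge0$.

Affine functions $\phi$ give both moment equations, unless $x_k(T)=b_{E_k}$. In that case they give $\int(b_{E_k}-x)\,d\nu_k=0$ and $\int d\nu_k\le0$. If $h(D_T)<0$, this case is the exceptional piece. If $h(D_T)=0$, all the masses vanish by (5.1).

For the signs take $\phi=(x_0-x)_+$ with $x_0$ near the left end. For an ordinary piece take also $\phi=(x-x_0)_+-b_{E_k}$ with $x_0$ near the right end. □

### 5.3. Rationality

**Theorem 5.3.** *If there is a critical path, then there is a rational critical path.*

**Proof.** A *junction* $c$ is a cluster with irrational coefficients, taken at a time $s\le T$ at which a piece or a bond begins or ends, or a density jumps. Let $y_c$ be the coefficient of its source at time $s$. The other coefficients in $c$ are rational, affine, increasing functions of $y_c$. We use these functions to regard $y_c$ as a common coordinate on all the curves of $c$.

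Every jump point of a density is rational, or is one of these functions of some $y_c$. Every atom is a rational affine function of the $y_c$. So we may regard the $y_c$ as variables and write $\nu_k(y)$. The moment equations of Lemma 5.2 become polynomial equations in $y$ with rational coefficients.

Attach the following *weights* to a junction $c$.

* For a piece $k$ running on a curve of $c$ just before $s$, let $w_k^-$ be its density there, in the common coordinate. Define $w_k^+$ in the same way just after $s$. In both cases put $\lambda_k=d\tau/dy_c$ along the piece.
* Suppose that a curve $E$ enters at time $s$ and meets a curve $G$ of $c$. Then $E$ is a source just after $s$, since otherwise (4.1) would give $d_G(s)\in\{0,L\cdot E\}$. For its first piece put $w^+_k=\partial d_G/\partial y_c>0$ and $\lambda_k=0$.

All other weights are zero. The measure $\nu_k(y)$ depends on $y_c$ exactly when $w_k^-\ne w_k^+$. We say that $y_c$ *occurs* if this holds for some $k$. If $s<T$, then
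$$
\sum_k w_k^-=\sum_k w_k^+ . \tag{5.3}
$$
To see this, let $W_c$ be the derivative of the coefficients of $c$ with respect to $y_c$. The densities just before and just after $s$ sum to $-(K+\Delta_{s-})\cdot W_c$ and $-(K+\Delta_{s+})\cdot W_c$, and the entering curves make up the difference.

*Step 1: a concave quadratic function.* Keep the functions $\ell_k$ fixed and put
$$
B(y')=\sum_k\int\ell_k\,d\nu_k(y').
$$
This is a sum of polynomials of degree at most two in the individual variables. At a junction all the relevant $\ell_k$ take the value $T-s$. So $y$ is a critical point of $B$, by (5.3), and $B(y)=\mathcal M(D)=0$. Also
$$
-\frac{\partial^2B}{\partial y_c^2}=\sum_k w_k^-(\lambda_k-\lambda)+\sum_k w_k^+(\lambda-\lambda_k), \tag{5.4}
$$
where $\lambda=0$ if $s=T$, and $\lambda$ is arbitrary otherwise.

For $s<T$, take $\lambda=\lambda_k$ if one piece $k$ of the source continues through $s$. If the source has a corner at $s$, take $\lambda$ strictly between the values for its two pieces. In the common coordinate, any other curve of $c$ agrees with the source at time $s$, and lies strictly above it at nearby times when it is itself a source. So $\lambda_k>\lambda$ for every piece which ends at $s$, and $\lambda_k<\lambda$ for every piece which begins there.

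The weights of all these pieces are non-negative, by Lemma 5.2. Thus (5.4) is non-negative. If it vanishes, then all these weights vanish, and (5.3) shows that $y_c$ does not occur. We conclude that **$y$ is the only real zero of $B$, regarded as a function of the variables which occur.**

*Step 2: square roots suffice.* Let $\mathbb E\subset\mathbb R$ be the field obtained from $\mathbb Q$ by repeatedly adjoining square roots of positive numbers. We claim that every $y_c$ which occurs lies in $\mathbb E$.

For a period $N$ let $\nu_N$ be the sum of the measures of its pieces. Let $j_{c,N}$ be the sum of their differences $w_k^--w_k^+$ at $c$. Suppose that $j_{c,N}\neq0$ for some $y_c\notin\mathbb E$. Choose $N$ so that none of its proper descendants has this property, and consider any such $c$ for this $N$.

Suppose that $s<T$. If a curve of $c$ other than its source is unpushed on one side of $s$, it is bonded on that side to the curve which pushes it at $s$. An entering curve is bonded to its neighbour in $c$. So the periods which are assigned weights at $c$ form a subtree of the forest of periods, joined by bonds which begin or end at $c$. By (5.3), $\sum_{N'}j_{c,N'}=0$. Hence $N$ is not the vertex of this subtree nearest the root, and the parent bond of $N$ begins or ends at $c$. If instead $s=T$, then $N$ ends at $c$.

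There are therefore at most two such junctions: one at the beginning of the parent bond of $N$, and one at the end of $N$. In particular $N$ does not contain the exceptional piece, whose period is a root with a rational end. So the mass and the first moment of $\nu_N$ vanish.

If the unknown quantities are the positions $x_1<x_2$ of two jumps, we obtain
$$
j_1x_1+j_2x_2\in\mathbb E,\qquad j_1x_1^2+j_2x_2^2\in\mathbb E,\qquad j_1,j_2\in\mathbb Q\setminus\{0\}.
$$
When $j_1+j_2\ne0$, elimination gives a quadratic equation for $x_1$ with non-zero leading coefficient. When $j_1+j_2=0$, both $x_1-x_2$ and $x_1+x_2$ lie in $\mathbb E$. If the unknowns are an atom at $0$ and one jump, the first moment gives the square of the position of the jump, and the mass then gives the atom. A single unknown is determined by the mass. In every case the unknowns lie in $\mathbb E$, a contradiction.

So every $\nu_N$ is defined over $\mathbb E$. If $y_c$ occurs although all $j_{c,N}$ vanish, it is a corner inside a period $N$, at which the density is constant and non-zero. The mass of $\nu_N$ to the left of this corner vanishes, and this is a linear equation for $y_c$ over $\mathbb E$. The claim follows.

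*Step 3: conjugation.* Let $\mathbb K\subset\mathbb R$ be generated by the $y_c$ which occur. Its degree is a power of two. If any $y_c$ occurs, the degree is even, and so is the number of real embeddings. There is then a real embedding $\iota$ other than the inclusion.

The point $\iota(y)$ satisfies all the moment equations. Each term of $B$ is a linear combination of their left-hand sides, so $B(\iota(y))=0$. By Step 1, $\iota(y)=y$, which is absurd. Hence no $y_c$ occurs.

*Step 4: moving the junctions.* Translate time so that $T$ is rational. Replace each $y_c$ by a nearby rational number, taking a smaller one when $s=T$. This moves the values of the coefficients at the ends of pieces and bonds to rational values, and fixes those which were already rational.

On each period regard time as a piecewise affine function of $x$. Proceeding from the roots to their descendants, replace it by a nearby rational piecewise affine function with corners at the moved values. For a root, require that it end at time $T$. For any other period, require that its parent bond begin and end at the times already assigned to them by the parent. These conditions prescribe the function at no more than two distinct points, so they can be met by adding a small rational affine function.

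Let $x_k'$ be the resulting affine functions of time, and define $D'$ by (5.2). This family is rational, convex, saturated and bounded by $b$. Every bond is a parent bond. So pieces which met at a cluster, or were bonded at the entry of a curve, still take their prescribed values at a common time. All other comparisons in (5.2) are decided by strict inequalities between values or, at these common times, between slopes, and these inequalities persist.

Thus $D'$ has the same periods, pieces and bonds as $D$. The density of a piece depends only on $x$ and on which edges at its curve are bonds. So the measures of $D'$ are the $\nu_k(y')$, and they equal $\nu_k$ because no variable occurs. By (5.1) and the moment equations, $\int h(D'_\tau)\,d\tau=0$.

By Proposition 4.1 and (2.3), the envelope of $D'$ is a non-zero rational polygonal path of zero action. We stop it to make it critical. □

## 6. From paths to test configurations

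### 6.1. Semiampleness

A rational path need not come from a test configuration, since nef divisors need not be semiample. We shall show that, on a critical path, a bad singularity would allow the action to be decreased. This is in the spirit of [25].

**Lemma 6.1.** *Let $D$ be critical, and let $P_s$ be big. Let $Z$ be effective, supported on $\Delta_s$ and the null curves of $P_s$, with $Z\cdot G\le0$ for every null curve $G$. Put $\Delta^*=\operatorname{supp}(D_s+Z)$. Then $(K+\Delta^*)\cdot Z\le0$ in each of the following cases.*

(a) *$s<T$, and the coefficient in $D$ of every component of $Z$ has a corner at $s$.*

(b) *$s=T$.*

(c) *$s$ is interior to the last segment of the path, and $P_T\equiv0$.*

**Proof.** As $P_s$ is big, $P_s-\eta Z$ is nef for small $\eta>0$. Each $P_\tau$ on an adjacent segment is a convex combination of $P_s$ and a nef class. So the families $D_\tau+\psi(\tau)Z$ below are paths for small $\varepsilon$, on a log resolution if necessary. Any curve newly added to the support is null at $s$, and changes the action by $O(\varepsilon^2)$.

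(a) Let $\psi$ be the tent function on $[s-\varepsilon,s+\delta]$ with peak $\theta\varepsilon$ at $s$. For small fixed $\theta$ and $\delta$ the family is convex. The action changes by $-\frac12\theta\varepsilon\delta\,(K+\Delta_{s+})\cdot Z+O(\varepsilon^2)$. So $(K+\Delta^*)\cdot Z\le(K+\Delta_{s+})\cdot Z\le0$.

(b) Let $\psi=\theta(\tau-T+\varepsilon)_+$. The change is $-\frac12\theta\varepsilon^2(K+\Delta^*)\cdot Z+O(\varepsilon^2)$, with an error independent of $\theta$. Take $\theta$ large.

(c) Let $\psi=\varepsilon(\tau-s)_+$, and stop at $T-R\varepsilon$, with $R$ large enough to preserve nefness. Since $h(D_T)=0$, the change is $-\frac12\varepsilon(T-s)^2(K+\Delta^*)\cdot Z+O(\varepsilon^2)$. □

**Proposition 6.2.** *On a rational critical path, $P_\tau$ is semiample at every corner and at $T$.*

**Proof.** Blow up so that, if $P_T$ is big, $\Gamma$ and the null curves of $P_T$ together have simple normal crossings. Let $P_s$ be big, and let $S$ be a connected component of its null locus. We claim that $S$ contracts to a rational singularity.

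If $S$ is disjoint from $\Delta_s$, it is $\rho$-exceptional and the claim is clear. Otherwise it meets a curve of $\Delta_s$ which is not in $S$, by Lemma 2.2(i). For $E\subset S$, let $Z$ be the divisor on $S$ with $Z\cdot E=-1$ which is orthogonal to the other components. All its coefficients are positive. Whenever Lemma 6.1 applies, it gives $-(K+S)\cdot Z>0$. This number is the log discrepancy of $E$ over the contracted surface. So the singularity is log terminal, and hence rational.

This settles the case $s=T$. For $s<T$ let $J\ge0$ be the jump of $\dot D$ at $s$. For $E\subset S$ the function $P_\tau\cdot E$ has a minimum at $s$, so $J\cdot E\le0$. Hence either $J$ is positive on all of $S$, or it vanishes on $S$ and its neighbours. In the first case (a) applies. In the second, $S$ stays null until the next corner.

Part of a rational configuration is rational, so we may continue forwards in time. The only remaining case is that $S$ is null on the last segment and $P_T$ is not big. If $P_T\equiv0$, case (c) applies. Otherwise $S$ is a proper part of a fibre of a ruling, and so is rational. This proves the claim, and Artin's theorem gives semiampleness wherever $P_\tau$ is big.

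A $\mathbb Q$-divisor which is numerically a positive multiple of the fibre of a ruling is semiample. So is a numerically trivial one if $q(X)=0$. It remains to exclude the case $P_T\equiv0$ with $q(X)>0$.

In that case $D_T\equiv L$. So $\Gamma$ is connected, and it contains a curve $C$ which is not contracted by the Albanese map and therefore has genus $g\ge1$. Take $s$ inside the last segment. By the claim, $C$ is not null. Let $Z=C+Z'$, with $Z'\ge0$ supported on null curves, be orthogonal to all null curves. A null curve which meets $\Gamma$ lies in $\Gamma$, so (c) gives
$$
0\ge(K+\Gamma)\cdot Z=(2g-2)+(K+C)\cdot Z'+(\Gamma-C)\cdot Z .
$$
Each term is non-negative, the second by Lemma 2.2(ii). So all three vanish. Vanishing of the third means that $C$ is the only curve of $\Gamma$ which is not null. Then $\dot D$ is a multiple of $Z$, and $h=(T-\tau)(K+\Gamma)\cdot\dot D=0$ on the last segment. This contradicts criticality. □

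### 6.2. Proof of Theorem 1

The implication (1) ⇒ (2) is Stoppa's theorem [29]; see also [3].

Assume (2). Then (2.3) holds by Proposition 2.4(ii). If (3) failed, there would be a rational critical path. By Propositions 6.2 and 2.4(i) it would give a non-trivial normal ample test configuration with vanishing Donaldson–Futaki invariant. So (3) holds.

Assume (3). Again (2.3) holds. If (1) failed, Propositions 3.3 and 4.2 would give a non-zero polygonal path of zero action, and hence a critical path. Theorem 5.3 would then give a rational critical path, contradicting (3). □

### 6.3. An example

Condition (3) is a real restriction, even for rational surfaces without vector fields. In $\mathbb P^1\times\mathbb P^1$ take the diagonal $C_0$ and three fibres $C_1,C_2,C_3$ of one projection. Let $S$ be the class of these fibres, and $F$ the class of a fibre of the other projection. Blow up four general points on each of the four curves. Their strict transforms are negative, so every holomorphic vector field preserves them, and is therefore zero. The class
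$$
L_0=\tfrac18\big(F+2S+3C_0+C_1+C_2+C_3\big)
$$
is nef and big, with $K\cdot L_0=0$. Its null locus is $\Gamma=\sum C_i$.

Nearby classes orthogonal to the $C_i$ are nef, and $K=2S-F-\Gamma$ takes both signs on them. So there is an ample rational class $A$ with $K\cdot A=0$. Put $L=L_0+\varepsilon A$ and
$$
D_\tau=\tau\big(C_0+\tfrac14(C_1+C_2+C_3)\big),\qquad 0\le\tau\le\tfrac38 .
$$
This is a path, and $h(D_\tau)=\varepsilon A\cdot\Gamma-\tau/4$. For small rational $\varepsilon>0$ its action is negative, and the class $L$ contains no scalar-flat Kähler metric.
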